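\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Concave Cost Multicommodity Flow in Minor-Free Networks\\
Is $(2+\epsilon)$-Approximable in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the undirected multicommodity flow problem in which every edge
has its own nondecreasing concave cost function, also known as nonuniform
buy-at-bulk network design. The best approximation ratio known for this
problem is logarithmic, even on planar networks. We give a deterministic
$2+\epsilon$ approximation algorithm for planar networks and, more
generally, for networks that exclude any fixed minor. Its running time is
quasi-polynomial in the size of the network and the total demand. The factor
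of 2 applies only to variable costs; fixed costs are approximated to within
$1+\epsilon$.

For the length-constrained Steiner forest problem on the same networks, our
method gives cost within $1+\epsilon$ of the optimum and path lengths within
$3+\epsilon$ of their bounds. We show that the constant 3 is best possible.
We also show that, already on planar networks, the flow problem is APX-hard
and its standard linear programming relaxation has a nearly logarithmic
integrality gap.
\end{abstract}

\section{Introduction}

Economies of scale make it cheaper to carry many shipments over one link
than over several. The basic model of this effect in freight and
communication networks is the concave cost multicommodity flow problem. Each
commodity must be sent from its source to its sink, and each edge charges a
concave function of the total flow on it. The functions on different edges
may be unrelated.

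Magnanti and Stratila \cite{MS12} show that, at a loss of $1+\epsilon$, this
problem becomes a fixed charge network design problem with few additional
edges. They solve the latter by a dual ascent heuristic \cite{BMW89}, and
observe small optimality gaps. Their reduction transfers any approximation
guarantee from fixed charges to concave costs. On general networks, however,
no constant guarantee is possible under a standard complexity assumption
\cite{And04}.

Physical networks are often planar or nearly so, and it is natural to ask
whether this structure permits a constant guarantee. Three things stand in
the way. The fixed and variable costs define two unrelated metrics, while
most tools for planar networks handle one. The linear programming relaxation
remains weak on planar networks, as we will show. Finally, when a separator
comes between the source and the sink of a commodity, the two sides must
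agree on where the commodity crosses, and there are too many commodities to
guess these decisions.

In this paper, we overcome these difficulties and obtain a ratio of
$2+\epsilon$ on every class of networks that excludes a minor. For a network
of size $n$, with demands of at least 1 that add up to $D$, the running time
is $2^{(\log (nD)/\epsilon)^{O(1)}}$ times a polynomial in the input size.
For fixed $\epsilon$, this is quasi-polynomial in the input size whenever
$D$ is, for example when the demands are uniform. To our knowledge, no
sublogarithmic ratio was known in quasi-polynomial time, even for planar
networks with unit demands. We do not know whether a constant ratio can be
achieved in polynomial time, or in quasi-polynomial time for exponentially
large demands.

\subsection{Previous Work}

Let $K$ be the number of commodities. Awerbuch and Azar \cite{AA97} study
the uniform case, where all cost functions are multiples of one function.
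Their method gives a ratio of $O(\log n)$ when combined with the tree
embeddings of \cite{FRT04}. Meyerson et al.\ \cite{MMP08} obtain $O(\log K)$
for nonuniform costs and a single sink.

For the general problem, Charikar and Karagiozova \cite{CK05} give the first
nontrivial ratio, and Chekuri et al.\ \cite{CHKS10} obtain $O(\log^4 K)$.
Kortsarz and Nutov \cite{KN11} obtain $O(\log^3 n)$ for polynomially bounded
demands. Recently, Gholami and Hajiaghayi \cite{GH26} reached $O(\log K)$ in
deterministic polynomial time by rounding the linear programming relaxation.
Andrews \cite{And04} rules out a ratio of $O(\log^{1/2-\epsilon} n)$ unless
$\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\operatorname{polylog} n})$. Under
this assumption, his reduction also excludes quasi-polynomial algorithms.

On planar networks, Bateni et al.\ \cite{BHM11} give an approximation scheme
for the Steiner forest problem, which is the case without variable costs.
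Work on planar networks with two metrics has focused on length constraints.
Hershkowitz and Huang \cite{HH25} treat a single sink, and Chekuri and Jain
\cite{CJ26} treat directed networks. For length-constrained Steiner forest,
Hershkowitz et al.\ \cite{HHJK26} obtain in polynomial time a cost ratio of
$O(\log^5 K/\epsilon^2)$ with lengths exceeded by a factor of $1+\epsilon$.
The algorithm of \cite{GH26} loses $O(\log K)$ in both cost and length. In
each of these results for two metrics, the cost ratio is at least
logarithmic.

We use several ideas from other work. Separators built from the Voronoi
diagram of a random sample are due to Har-Peled \cite{HP14} and, in planar
graphs, to Pilipczuk et al.\ \cite{PLW18}, who build on \cite{MP15}. Metrics
that mix cost and length appear in \cite{HHZ21,HH25,HHJK26}, and the last of
these papers also bounds the length of a detour by the cost of the path it
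replaces. Other sources are noted where they are used.

\subsection{Our Results}

In Section \ref{sect:fixed}, we pass to the fixed charge problem. In Section
\ref{sect:minor}, we show that after a few nodes are removed from a
minor-free network, any spanning forest with $N$ trees contains a balanced
separator made of $O(\sqrt N)$ paths.

In Section \ref{sect:split}, we prove the structural result behind our
algorithms. Any solution can be split into two parts that interact through
polylogarithmically many nodes, while its cost and all its distances grow by
a factor close to 1. The separator comes from a list that can be enumerated
without knowing the solution. We find it in a forest that changes metric
from one length scale to the next, so that each of its paths stays away from
most of the solution at all smaller scales.

In Section \ref{sect:flow}, we obtain the $2+\epsilon$ approximation
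algorithm (Theorem \ref{th:main}). When a commodity is separated, we let its
source and sink choose their crossing points independently, and charge them
prices that are high enough to pay for any disagreement. This doubles the
commodity's variable cost, but it happens at most once in the entire
recursion. In Section \ref{sect:ext}, we extend the algorithm to
length-constrained Steiner forest (Theorem \ref{th:lc}).

In Section \ref{sect:lower}, we prove lower bounds for planar networks. The
flow problem is APX-hard, so the ratio $2+\epsilon$ cannot be replaced by
$1+\epsilon$, and the length factor in Theorem \ref{th:lc} cannot be lowered
below 3. The integrality gap is $\Omega(\log n/\log\log n)$, so no analysis
based on the standard relaxation alone can give a constant ratio. The best
constant for the flow problem remains open.

\section{Concave Costs and Fixed Charges}
\label{sect:fixed}

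Fix a complete graph on at least five nodes, and call a graph
\emph{minor-free} if it does not have this graph as a minor. Constants in
$O(\cdot)$ may depend on the excluded minor. Parallel edges are allowed.

Let $G=(V,E)$ be an undirected minor-free network, and $n=|V|+|E|$.
Commodity $k\in[K]=\{1,\dots,K\}$ has a source $s_k$, a sink $t_k\ne s_k$ in
the same component, and a demand $d_k\ge1$. Let $D=\sum_k d_k$. Each edge
has a nondecreasing concave function $\phi_e:\mathbb R_+\to\mathbb R_+$ with
$\phi_e(0)=0$, given by an oracle for its value and right derivative. Writing
$x^k_e$ for the flow on $e$ in both directions together, the problem is
\begin{equation}
\label{mp:conc}
Z^*_{\ref{mp:conc}}=\min\Bigl\{\sum_{e\in E}\phi_e\Bigl(\sum_{k=1}^K
d_kx^k_e\Bigr): x^k\text{ is a unit $s_k$--$t_k$ flow},\ k\in[K]\Bigr\}.
\end{equation}
By concavity, some optimal solution sends each commodity along one path, so
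the flow on each edge is in $\{0\}\cup[1,D]$.

By \cite[proof of Lemma 1]{MS12}, the tangents to $\phi_e$ at the points
$(1+\epsilon)^p$, $0\le p\le\lceil\log_{1+\epsilon}D\rceil$, have
nonnegative coefficients, lie above $\phi_e$, and have a lower envelope of
at most $(1+\epsilon)\phi_e$ on $[1,D]$. We replace each edge by one
parallel edge for each tangent, and keep the notation $G$, $E$, and $n$. The
intercept of the tangent is the \emph{cost} $c_e$ of the new edge, and the
slope is its \emph{length} $\ell_e$. Let $\dist_H$ denote distance with
respect to $\ell$ in the graph $(V,H)$. We obtain the fixed charge problem
\begin{equation}
\label{mp:fix}
Z^*_{\ref{mp:fix}}=\min_{H\subseteq E}\ c(H)+\sum_{k=1}^K
d_k\dist_H(s_k,t_k).
\end{equation}
Then $Z^*_{\ref{mp:fix}}\le(1+\epsilon)Z^*_{\ref{mp:conc}}$. Since each
$\phi_e$ is subadditive, any solution to \eqref{mp:fix} yields a solution to
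\eqref{mp:conc} of no greater value. We will compare our output with
\begin{equation}
\label{mp:two}
Z^*_{\ref{mp:two}}=\min_{H\subseteq E}\ c(H)+2\sum_{k=1}^K
d_k\dist_H(s_k,t_k)\ \le\ 2Z^*_{\ref{mp:fix}}.
\end{equation}

Next, we round the data. Let $Z_0$ be the maximum over $k$ of the
$s_k$--$t_k$ distance with edge weights $c_e+d_k\ell_e$. Then $Z_0\le
Z^*_{\ref{mp:two}}\le2KZ_0$, and the case $Z_0=0$ is trivial. Delete the
edges with $c_e+\ell_e>2KZ_0$, which no commodity uses in an optimal
solution to \eqref{mp:two}. Round all costs and lengths up to positive
multiples of $\epsilon Z_0/(3nD)$. This increases $Z^*_{\ref{mp:two}}$ by at
most $\epsilon Z_0$.

After scaling, we can therefore assume that \emph{all costs and lengths are
positive integers}, and that $n$, $K$, $c(E)$, and $\ell(E)$ are at most a
power of two $\Lambda=(nD/\epsilon)^{O(1)}$. Define $h$ by $2^h=2\Lambda$.
We use an accuracy parameter $\eta\in(0,\frac1{100}]$, to be chosen later,
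and call a quantity \emph{polylogarithmic} if it is $(h/\eta)^{O(1)}$.

Whenever we take shortest paths, we break ties by adding $2^j\zeta$ to the
weight of the $j$th edge, with $\zeta>0$ infinitesimal. We call the
resulting unique shortest paths \emph{canonical}. Their subpaths are also
canonical.

\section{Minor-Free Networks}
\label{sect:minor}

We use the structure theorem of Robertson and Seymour \cite{RS03}; see also
\cite{DMW17}. It is needed only in the analysis. The \emph{torso} of a bag
in a tree decomposition is the graph induced by the bag, with its
intersection with each adjacent bag made into a clique. The theorem gives a
constant $\kappa$ such that every minor-free graph has a tree decomposition
in which each torso, after the deletion of at most $\kappa$ nodes, is
\emph{nearly embedded}. This means that it is the union of a graph $J_0$
embedded in a surface of Euler genus at most $\kappa$, and at most $\kappa$
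pairwise disjoint graphs called \emph{vortices}, as follows. The vortices
correspond to disjoint closed discs in the surface. Each disc meets $J_0$
exactly in the nodes $x_1,\dots,x_p$ that its vortex shares with $J_0$, and
these \emph{boundary nodes} lie in this order on the boundary of the disc.
The vortex has a path decomposition $X_1,\dots,X_p$ with $x_j\in X_j$ and
$|X_j|\le\kappa$. The cliques of a nearly embedded graph have size $O(1)$.

An \emph{upward path} in a rooted forest is a path from a node to one of its
ancestors, or a single node. The next lemma adapts an argument used for a
single tree in \cite{Epp00,DMW17}.

\begin{lemma}
\label{lm:embed}
Let $F$ be a rooted forest with $N\ge1$ roots that is a subgraph of a nearly
embedded graph $J$. Then $J[V(F)]$ has a tree decomposition in which every
bag is the node set of a union of $O(\sqrt N)$ upward paths of $F$.
\end{lemma}
\begin{proof}
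We extend $J_0$ to an embedded graph $J^+$, allowing loops and parallel
edges. In each disc, add a \emph{hub} adjacent to $x_1,\dots,x_p$, and join
consecutive boundary nodes along the boundary. Then add edges until the
graph is connected and every face is a disc with at most three corners.

Next, we define a spanning forest $F^+$ of $J^+$. The hubs are roots, and
each boundary node is a child of its hub. Every other node of $V(F)\cap
V(J_0)$ keeps its parent from $F$, or remains a root. The remaining nodes
are attached one at a time as leaves. Thus $F^+$ has at most $N+\kappa$
roots. The path in $F^+$ from a node $v$ to its root contains at most one
boundary node, and its nodes in $V(F)$, if any, form an upward path of $F$.
Let $R(v)$ consist of these nodes, together with $X_j\cap V(F)$ if the path
contains a boundary node $x_j$. Then $R(v)$ is a union of at most $\kappa+1$
upward paths.

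Let $J^*$ be the graph on the faces of $J^+$ formed by the duals of the
edges outside $F^+$. It is connected, since $F^+$ is a forest. By Euler's
formula, $|E(J^*)|-|V(J^*)|\le N+2\kappa$. Repeatedly deleting nodes of
degree one and suppressing nodes of degree two therefore leaves $O(N)$
nodes, and does not change the treewidth unless it is at most two. A graph
with $O(N)$ nodes on a fixed surface has treewidth $O(\sqrt N)$
\cite{AST90}. Take a tree decomposition of $J^*$ of width $O(\sqrt N)$, and
in each bag replace each face by the sets $R(v)$ of its corners $v$.

To see that this gives a tree decomposition of $J[V(F)]$, let $\Phi(x)$ be
the set of faces incident to the subtree of $F^+$ rooted at $x$. Walking
around this subtree, we visit these faces cyclically and cross an edge of
$F^+$ at most once. Hence $\Phi(x)$ is connected in $J^*$. If $u\in V(F)$ is
in no vortex, the faces that contribute $u$ are those in $\Phi(u)$. If $u$
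is in a vortex, they are those in $\bigcup_{j:u\in X_j}\Phi(x_j)$. This set
is also connected, since the indices form an interval and consecutive
boundary nodes share a face. So the bags containing $u$ form a nonempty
subtree. Finally, the ends of any edge of $J$ are corners of a common face
or belong to a common set $X_j$.
\end{proof}

Given nonnegative node weights, we call a set $S$ \emph{balanced} if each
component of $G-S$ has at most half of the total weight.

\begin{lemma}
\label{lm:sep}
Every node-weighted minor-free graph $G$ has a set $A$ of at most $\kappa$
nodes with the following property. If $F$ is a rooted spanning forest of
$G-A$ with at most $N$ roots in each component of $G-A$, then $A$ together
with some $O(\sqrt N)$ upward paths of $F$ is balanced.
\end{lemma}
\begin{proof}
Every tree decomposition has a balanced bag. Let $W$ be such a bag in the
decomposition from the structure theorem, and let $A\subseteq W$ be the set
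whose deletion from the torso leaves a nearly embedded graph $J$. We can
assume that some component $G'$ of $G-A$ has more than half of the weight.
Then $W'=W\cap V(G')$ is nonempty. Each component of $G'-W'$ is a component
of $G-W$, and its neighbors in $W'$ form a clique of $J$.

Define a forest $F'$ on $W'$ by taking as the parent of each node its
nearest proper ancestor in $W'$. By the clique property, $F'$ is a subgraph
of $J$. A root of $F'$ is either a root of $F$ or a neighbor of a component
of $G'-W'$ that contains a root of $F$. Hence $F'$ has $O(N)$ roots, and we
apply Lemma \ref{lm:embed} to it.

Assign each node of $W'$ to a bag containing it, and each component of
$G'-W'$ to a bag containing its neighbors in $W'$. Choose a bag $X$ such
that each branch of the decomposition tree at $X$ is assigned at most half
of the total weight. A component of $G'-X$ is either a component of $G'-W'$
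assigned to $X$, or is assigned entirely to one branch. Therefore $A\cup X$
is balanced. Each upward path of $F'$ is contained in an upward path of $F$,
and a superset of a balanced set is balanced.
\end{proof}

\subsection{Covering Distances by Trees}

We need two further tools. The first is the construction behind the distance
oracles of Thorup \cite{Tho04} and of Abraham and Gavoille \cite{AG06}.

\begin{lemma}
\label{lm:cover}
Let $J$ be a minor-free graph with positive lengths and at most $3\Lambda$
nodes, and let $L>0$. There is a family of rooted subtrees of $J$, with each
node in $O(h/\eta)$ of them, such that any two nodes at distance
$\lambda\le L$ belong to a tree in which their distances to the root add up
to at most $\lambda+2\eta L$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lm:sep} with unit weights and one shortest path tree in
each component of $J-A$. We obtain a balanced set consisting of $A$ and
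$O(1)$ shortest paths of $J-A$. For each node of $A$, take a shortest path
tree of the ball of radius $2L$ around it in $J$. On each path, choose a
maximal set of nodes at pairwise distances greater than $\eta L$, and take
the corresponding trees in $J-A$. A node lies in at most $4/\eta+1$ trees
for each path. Delete the balanced set and recurse on the components. The
recursion has depth $O(h)$.

Given a path of length $\lambda\le L$, consider the first call that deletes
one of its nodes. If the path meets $A$, we use the tree of such a node.
Otherwise, the path lies in $J-A$, and passes within distance $\eta L$ of a
chosen node in this graph. We use the tree of that node.
\end{proof}

Deleting edges from a rooted tree breaks it into \emph{pieces}, each rooted
at its highest node.

\begin{lemma}
\label{lm:cut}
For any rooted tree $T$ and $\sigma>0$, we can delete at most $c(T)/\sigma$
edges so that every upward path within a piece has cost at most $\sigma$.
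\end{lemma}
\begin{proof}
While some upward path has cost greater than $\sigma$, choose one whose top
edge is lowest. Delete this edge and set aside the subtree below it as a
piece. Each step removes cost greater than $\sigma$ from the tree.
\end{proof}

\section{Splitting a Solution}
\label{sect:split}

We begin with the separators that the algorithm will enumerate. For
$A\subseteq V$, let $G_A$ be obtained from $G$ by replacing each node of $A$
with one copy of degree one for each incident edge. The graph $G_A$ is
minor-free, has edge set $E$, and has at most $3\Lambda$ nodes. We regard
its walks also as walks in $G$.

Let $M=O(h^5/\eta^2)$ be an integer, specified below, that depends only on
$h$, $\eta$, and the excluded minor. Given $A$ and an integer
$B\in[\Lambda]$, let $\sigma=\eta B/(18M)$. For $i\in\{0,\dots,h+1\}$, let
$\mu_i$ denote distance in $G_A$ with edge weights
\begin{equation}
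\label{eq:mu}
\frac{\ell_e}{2^i}+\frac{c_e}{\sigma}.
\end{equation}
Note that $\mu_0\ge\mu_1\ge\dots\ge\mu_{h+1}$.

A \emph{frame} consists of a set $A$ of at most $\kappa$ nodes, an integer
$B\in[\Lambda]$, and at most $M$ paths in $G-A$, called \emph{spokes}. Each
spoke has a \emph{level} $i\in\{0,\dots,h+1\}$ and is canonical for $\mu_i$.
A spoke is determined by its level and ends, so there are $\Lambda^{O(M)}$
frames. The \emph{separator} $S$ of the frame consists of $A$ and the nodes
of the spokes.

The \emph{index} $\ind(v)$ of a node $v\in V\setminus A$ is the largest
$i\ge1$ such that $\mu_{i-1}(v,Q)\le6$ for some spoke $Q$ of level $i$. If
there is no such $i$, or if $v\in A$, we let $\ind(v)=0$. Every node of a
spoke of level $i$ has index at least $i$.

Now fix a set $H\subseteq E$ and two nonnegative weight functions $w_0$ and
$w$ on $V$. We construct a frame adapted to them in four steps. Let $A$ be
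given by Lemma \ref{lm:sep} for the weights $w_0$, and let
$B=\max\{1,c(H)\}$.

\begin{enumerate}[label=\arabic*)]
\item
\emph{Pieces.} Apply Lemma \ref{lm:cover} to the subgraph of $G_A$ with edge
set $H$, for each $L\in\{1,2,4,\dots,2^h\}$. Each node is in at most
$\omega=O(h^2/\eta)$ of the trees, where $\omega\ge1$, so their total cost
is at most $\omega B$. Two distinct nodes at distance $\lambda$ in this
subgraph are joined by a walk of length at most $(1+4\eta)\lambda$ that goes
up to the root of one tree and then down. Cut every tree into pieces by
Lemma \ref{lm:cut} with threshold $\eta\sigma$. This deletes at most
$18\omega M/\eta^2$ edges in total, which we call \emph{cut edges}.

\item
\emph{Centers.} For a node $v$ of $G_A$, let
\[
\nu(v)=\frac{\text{total cost of the pieces rooted at }v}{\omega B}
+\frac{w(v)}{w(V)},
\]
omitting the second term if $v$ is a copy or $w(V)=0$. The total of $\nu$ is
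at most 2. For $i\in[h+1]$ and a path $Q$ that is canonical for $\mu_i$, we
call $\{v:\mu_{i-1}(v,Q)\le9\}$ the \emph{range} of $(Q,i)$. There are
$2^{O(h)}$ ranges. Let $\theta=\eta/(2\omega M)$. A sample of $N$ nodes,
drawn independently in proportion to $\nu$, misses a given range of
$\nu$-weight at least $\theta$ with probability at most $e^{-\theta N/2}$.
Hence some set $C$ of at most $N=O(h/\theta)$ nodes meets all such ranges.
Add to $C$ one node from each component of $G_A$.

\item
\emph{Spokes.} Define the level of a node $v$ of $G_A$ as the least $i\le h$
with $\mu_i(v,C)\le9$, and as $h+1$ if there is none. If $v\notin C$ has
level $i$, let its parent be the next node on the canonical path from $v$ to
$C$ for $\mu_i$. The parent has either a lower level, or the same level and
a smaller $\mu_i$-distance to $C$. We thus obtain a forest with root set
$C$. A copy has at most one child, and none unless it is in $C$. Deleting
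the copies therefore leaves a spanning forest of $G-A$ with at most $N+1$
roots in each component.

Lemma \ref{lm:sep} gives $O(\sqrt N)$ upward paths of this forest. Partition
the nodes of each into at most $h+2$ maximal subpaths of constant level, and
take these as the spokes. A spoke of level $i$ is an initial part of a
canonical path to $C$ for $\mu_i$, so it is canonical. The number of spokes
is $O(h\sqrt N)=O\bigl(h\sqrt{h\omega M/\eta}\bigr)$. This is at most $M$
when $M$ is a sufficiently large constant times $h^3\omega/\eta$, which is
how we choose $M$.

\item
\emph{Portals.} A spoke of level $i\le h$ has weight at most 9 in
\eqref{eq:mu}, so its length is at most $9\cdot2^i$ and its cost is at most
$9\sigma$. Mark at most $9M/\eta+1$ of its nodes so that each of its nodes
is within length $\eta2^i/M$ of a marked node along the spoke. The set $P_0$
of \emph{portals} consists of the marked nodes, the nodes of $A$, and the
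ends of the cut edges. Its size is polylogarithmic.
\end{enumerate}

The separator $S$ is balanced for $w_0$. Call a piece \emph{exposed} if its
root is in the range of a spoke of level at least 1. Let $H_0$ consist of
the edges of the exposed pieces and of the spokes of level at most $h$.

\begin{lemma}
\label{lm:cheap}
$c(H_0)\le\eta\,c(H)$ and $w(\{v:\ind(v)\ge1\})\le\eta\,w(V)$.
\end{lemma}
\begin{proof}
Every node $v$ of a spoke of level $i\ge1$ has $\mu_{i-1}(v,C)>9$. The range
of the spoke thus misses $C$, and has $\nu$-weight less than $\theta$. The
union of these ranges has $\nu$-weight at most $M\theta=\eta/(2\omega)$. It
contains all nodes of positive index, which gives the second inequality. It
also follows that the exposed pieces cost at most $\eta B/2$. The spokes in
$H_0$ cost at most $9\sigma M=\eta B/2$. This proves the first inequality if
$H\ne\emptyset$. Otherwise $c(H_0)\le\eta<1$, and so $H_0$ is empty.
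\end{proof}

Let $V_1,V_2$ be any partition of $V\setminus S$ into unions of components
of $G-S$. Let $E_1$ be the set of edges with an end in $V_1$, let
$E_2=E\setminus E_1$, and define
\begin{equation}
\label{eq:sides}
H_j=H_0\cup(H\cap E_j),\qquad j\in\{1,2\}.
\end{equation}
Then $c(H_1)+c(H_2)\le(1+2\eta)c(H)$. We now show that $H_1$ and $H_2$
nearly preserve all distances of $H$, even if we may switch between them
only at portals.

Cutting a walk at every visit to a portal divides it into \emph{legs}. If
the walk starts or ends at a portal, its first or last leg has no edges. If
it visits no portal, it has a single leg.

\begin{theorem}
\label{th:split}
Let $u\ne v$ and $\lambda=\dist_H(u,v)<\infty$. There is a walk from $u$ to
$v$ of length at most $(1+9\eta)\lambda$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item
Every leg lies in $H_1$ or in $H_2$. For each $j$, the first leg lies in
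$H_j$ if $u\in V_j\cup S$, and the last leg lies in $H_j$ if
$v\in V_j\cup S$.
\item
The first leg lies in $H_0$ if $2\lambda<2^{\ind(u)}$, and the last leg lies
in $H_0$ if $2\lambda<2^{\ind(v)}$.
\item
If the walk meets $S$ but visits no portal, and
$i=\min\{\ind(u),\ind(v)\}\le h$, then one of its nodes is joined to a
portal by a path in $H_0$ of length at most $\eta(2^i+2\lambda)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Divide a shortest $u$--$v$ path in $H$ at the nodes of $A$. Each part is a
path in $G_A$, and we replace it by the walk through a tree root from step
1. The result has length at most $(1+4\eta)\lambda\le2\lambda\le2^h$. It is
a concatenation of cut edges and nonempty \emph{segments}, with consecutive
ones meeting at portals. Here a segment is a walk in one piece that goes up
to the root of the piece and then down; either part may be empty. Its cost,
counted with multiplicity, is at most $2\eta\sigma$.

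Consider a segment with length in $[2^m,2^{m+1})$, where $0\le m\le h$. Each
of its nodes is within $\mu_m$-distance $2+\eta\le3$ of the root of its
piece. Consequently,
\begin{equation}
\label{eq:exposed}
\text{if the segment has a node of index greater than $m$, then its piece is
exposed.}
\end{equation}
Indeed, if this index is $i>m$, then $\mu_{i-1}\le\mu_m$, and so the root is
within $\mu_{i-1}$-distance $3+6$ of a spoke of level $i$.

We leave the cut edges and the segments in exposed pieces unchanged. By
\eqref{eq:exposed}, any other segment meets only spokes of level at most
$m$, and these lie in $H_0$. We reroute such a segment as follows. Let $y$
be its first visit to a spoke, let $Q$ be a spoke containing $y$, and let
$y'$ be its last visit to $Q$. Replace the subwalk $W$ from $y$ to $y'$ by a
round trip along $Q$ from $y$ to the nearest marked node, followed by the
subpath $Q[y,y']$. Repeat with the first visit to a spoke that comes
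strictly after $y'$. Each spoke is used at most once.

If $Q$ has level $i$, then $Q[y,y']$ is a shortest path for $\mu_i$, and
therefore
\[
\ell(Q[y,y'])\le\ell(W)+2^i\,c(W)/\sigma\le\ell(W)+2^m\,c(W)/\sigma.
\]
The replaced subwalks do not overlap, so the last terms add up to at most
$2\eta2^m$. The round trips add at most $M\cdot2\eta2^m/M$. The segment thus
grows by a factor of at most $1+4\eta$, and the final walk has length at
most $(1+4\eta)^2\lambda\le(1+9\eta)\lambda$.

To prove (a), note that a cut edge is a leg by itself and belongs to $H$,
while a segment in an exposed piece lies in $H_0\subseteq H_1\cap H_2$. In
any other segment, each use of a spoke and each visit to $A$ passes through
a portal. Hence a leg consists of a subwalk of the original segment with no
interior node in $S$, possibly preceded and followed by edges of spokes.
This subwalk lies in $E_1$ or in $E_2$, and it lies in $E_j$ if it has a
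node in $V_j$. This proves (a), except when $u$ or $v$ is on a spoke and is
an end of a rerouted segment. In that case the corresponding leg lies on a
spoke, and so in $H_0$.

To prove (b), we can assume that $u$ is not a portal. The walk then begins
with a segment for which $2^m\le2\lambda<2^{\ind(u)}$. By
\eqref{eq:exposed}, this segment lies in $H_0$. The argument for $v$ is the
same.

In case (c), the walk is a single segment. It was not rerouted, since it
visits no portal. It meets a spoke $Q$, say of level $i'$. If $i'>m$, then
$u$ and $v$ are both within $\mu_{i'-1}$-distance 6 of $Q$, and so
$i'\le i$. Otherwise $2^{i'}\le2^m\le2\lambda$. In both cases $i'\le h$, so
$Q$ lies in $H_0$, and it leads to a portal within length
$\eta2^{i'}\le\eta(2^i+2\lambda)$.
\end{proof}

\subsection{Estimating Distances to Portals}

The algorithm cannot guess the distance in $H$ from every node to every
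portal. It can, however, guess lower estimates that remain consistent with
the distances between portals. The idea of representing a solution by a few
nodes, and buying cheap paths to remove the resulting ambiguities, comes
from the Steiner forest algorithm of Bateni et al.\ \cite{BHM11}.

\begin{lemma}
\label{lm:est}
For a set $P\subseteq V$ of polylogarithmic size, we can list, in time
$2^{(h/\eta)^{O(1)}}$, functions $g:V\times P\to\mathbb Z_+\cup\{\infty\}$
with the following property. For every $H\subseteq E$, there are a listed
function $g$ and a set $H^+\supseteq H$ with $c(H^+)\le(1+\eta)c(H)$ such
that, for $v\in V$ and $p,q\in P$,
\[
g(v,p)\le\dist_H(v,p),\qquad \dist_{H^+}(p,q)\le g(v,p)+g(v,q).
\]
\end{lemma}
\begin{proof}
We can assume $P\ne\emptyset$. For $H=\emptyset$, take $g=\dist_H$.
Otherwise, let $\sigma'=\eta\,c(H)/(2|P|^2)$. For each $p\in P$, cut a
shortest path tree of $H$ rooted at $p$ by Lemma \ref{lm:cut} with threshold
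$\sigma'$. The set $U$ of all roots of pieces has size at most
$|P|(1+2|P|^2/\eta)$. Let $\rho(v,z)$ be the least length of a $v$--$z$ path
in $G$ of cost at most $\sigma'$, and define
\[
g(v,p)=\min_{z\in U}\ \rho(v,z)+\dist_H(z,p).
\]
This function is determined by $c(H)$, the set $U$, and $|U||P|$ values in
$\{0,\dots,\Lambda,\infty\}$. We enumerate these, and compute $\rho$ by
dynamic programming in time $\Lambda^{O(1)}$.

The first inequality follows by taking $z$ to be the root of the piece
containing $v$ in the tree of $p$. For the second, given $p$ and $q$, choose
$v$ to minimize $g(v,p)+g(v,q)$. If the minimum is finite, add to $H$ the
two paths that realize the terms $\rho$ in $g(v,p)$ and $g(v,q)$. Over all
$p$ and $q$, this adds cost at most $2|P|^2\sigma'=\eta\,c(H)$.
\end{proof}

\section{Concave Cost Multicommodity Flow}
\label{sect:flow}

Our algorithm is recursive. All subproblems use the whole network $G$; only
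the commodities are divided.

A \emph{subproblem} $I$ has a set $P\subseteq V$ of portals, two symmetric
tables $a$ and $b$ on $P\times P$, and a list of requests. The tables are
zero on the diagonal, and their other entries are positive integers or
$\infty$. The table $a$ describes connections that the subproblem may use.
We write $H+a$ for the graph $(V,H)$ with an additional \emph{link} of
length $a(p,q)$ between every two portals. The table $b$ describes
connections that the subproblem must build. We call $H\subseteq E$
\emph{$\gamma$-feasible} if
\[
\dist_H(p,q)\le\gamma\,b(p,q),\qquad p,q\in P.
\]
Note that links cannot be used to meet this condition.

Each request $r$ has a demand $d_r$, and is of one of two types. A
\emph{pair} $(s,t)$ has two terminals $s\ne t$. A \emph{half} $(s,\pi)$ has
one terminal $s$ and prices $\pi:P\to\mathbb R_+\cup\{\infty\}$. Their
lengths under $H$ are, respectively,
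\[
L_r(H)=\dist_{H+a}(s,t)\qquad\text{and}\qquad
L_r(H)=\min_{p\in P}\ \dist_{H+a}(s,p)+\pi(p).
\]
Let $\tau$ be the number of terminals, counted with multiplicity. The
\emph{value} of $H$ is $c(H)+\sum_r d_rL_r(H)$. We compare it with
\begin{equation}
\label{mp:sub}
Z^*(I)=\min\Bigl\{c(H)+2\sum_{\text{pairs }r}d_rL_r(H)
+\sum_{\text{halves }r}d_rL_r(H): H\text{ is 1-feasible}\Bigr\}.
\end{equation}
The initial subproblem has no portals and one pair for each commodity, so
that $Z^*(I)=Z^*_{\ref{mp:two}}$.

To divide $I$, we choose a set $P'\supseteq P$ and two tables $b_1,b_2$ on
$P'$. Let $b'$ be the shortest path metric on $P'$ generated by $b_1$ and
$b_2$, and let $a'$ be the one generated by $a$, $b_1$, and $b_2$. We
require that
\begin{equation}
\label{eq:oblig}
b'(p,q)\le(1+9\eta)\,b(p,q),\qquad p,q\in P.
\end{equation}
The child $I_j$ has portals $P'$ and tables $a'$ and $b_j$. Each request is
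either passed to one child, with any prices extended by $\infty$ to $P'$, or
\emph{halved}. Only pairs can be halved. To halve $(s,t)$, we give $(s,\pi)$
to $I_1$ and $(t,\pi)$ to $I_2$, each with the demand of the pair, for
prices that satisfy
\begin{equation}
\label{eq:price}
a'(p,q)\le\pi(p)+\pi(q),\qquad p,q\in P'.
\end{equation}

\begin{lemma}
\label{lm:merge}
Let $\gamma\ge1$, and let $Y_j$ be $\gamma$-feasible for $I_j$,
$j\in\{1,2\}$. Then $Y=Y_1\cup Y_2$ is $(1+9\eta)\gamma$-feasible for $I$.
The length of each request under $Y$ is at most $\gamma$ times its length in
its child or, if it was halved, $\gamma$ times the total length of its
halves.
\end{lemma}
\begin{proof}
On $P'$ we have $\dist_Y\le\gamma b'$ and $\dist_{Y+a}\le\gamma a'$. The
first inequality and \eqref{eq:oblig} give feasibility. By the second, each
link used in a child can be replaced by a path in $Y+a$ that is at most
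$\gamma$ times as long. If the two halves of a pair choose the portals $p$
and $q$, then by \eqref{eq:price} these are joined in $Y+a$ within length
$\gamma(\pi(p)+\pi(q))$.
\end{proof}

Next, we describe the divisions that the algorithm tries when $\tau>6$. A
\emph{guess} consists of:
\begin{enumerate}[label=\arabic*)]
\item
a frame whose separator $S$ is balanced when each node is weighted by the
number of terminals at it;
\item
a set $P_0\subseteq V$ that obeys the size bound for portals in Section
\ref{sect:split}, defining $P'=P\cup P_0$;
\item
tables $b_1,b_2$ on $P'$, with finite entries at most $\Lambda$, that
satisfy \eqref{eq:oblig};
\item
functions $g_1,g_2$ from the list of Lemma \ref{lm:est} for $P'$, such that
$b_j(p,q)\le g_j(v,p)+g_j(v,q)$ for all $j$, $v$, $p$, and $q$.
\end{enumerate}

Given a guess, regard each component of $G-S$ as an item, and each terminal
located in $S$ as a separate item. No item has more than $\tau/2$ terminals.
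Hence we can group the items, by a fixed rule, into two \emph{sides} with at
most $2\tau/3$ terminals each. This defines the sets $V_1$ and $V_2$. A
request whose terminals are all on side $j$ is passed to $I_j$.

Every other request is a \emph{separated} pair $r=(s,t)$, written with $s$
on side 1 and $t$ on side 2. Let $\ind(r)=\min\{\ind(s),\ind(t)\}$. If we
decide to halve $r$, we use the prices
\begin{equation}
\label{eq:pi}
\pi(p)=\frac{f_1(s,p)+f_2(t,p)}2,\qquad\text{where }
f_j(v,p)=\min_{q\in P'}\ g_j(v,q)+a'(q,p).
\end{equation}
Condition 4 and the triangle inequality for $a'$ give
$a'(p,q)\le f_j(v,p)+f_j(v,q)$. Averaging this over $(j,v)=(1,s)$ and
$(2,t)$ proves \eqref{eq:price}. Otherwise we \emph{keep} $r$. The kept
pairs are distributed between the children as evenly as possible. Whichever
pairs are kept, each child has at most $2\tau/3+1\le5\tau/6$ terminals.

\begin{lemma}
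\label{lm:guess}
Let $H$ be 1-feasible for $I$, with all lengths $L_r=L_r(H)$ finite. There
are a guess and sets $H_0,H_1^+,H_2^+\subseteq E$ such that
$H_0\subseteq H_1^+\cap H_2^+$, $\dist_{H_j^+}=b_j$ on $P'$,
\[
c(H_0)\le\eta\,c(H),\qquad c(H_1^+)+c(H_2^+)\le(1+4\eta)\,c(H),
\]
and the following hold when lengths are measured with the links $a'$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
A request $r$ whose terminals are on side $j$ has length at most
$(1+9\eta)L_r$ under $H_j^+$.
\item
Call a separated pair $r$ \emph{short} if $\ind(r)=h+1$ or
$2L_r<2^{\ind(r)}$. Each short pair has length at most $(1+9\eta)L_r$ under
$H_0$. Moreover, $\sum_{\mathrm{short}}d_rL_r\le
\eta\sum_{\mathrm{pairs}}d_rL_r$.
\item
Let $r$ be a separated pair with $\ind(r)\le h$, and let
$L'_r=(1+13\eta)L_r+2\eta\,2^{\ind(r)}$. If $r$ is halved, the lengths of
its halves under $H_1^+$ and $H_2^+$ are at most $\frac32L'_r$ each, and at
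most $2L'_r$ in total.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the construction of Section \ref{sect:split} to $H$. Let $w_0$ count
terminals, and let $w(v)$ be the sum of $d_rL_r$ over the pairs with a
terminal at $v$. We obtain a frame, the set $P_0$, and the set $H_0$. The
sides determined by the frame define $H_1$ and $H_2$ through
\eqref{eq:sides}. Lemma \ref{lm:est}, applied to $H_j$ and $P'$, gives $g_j$
and $H_j^+$. Let $b_j=\dist_{H_j^+}$ on $P'$. Condition 4 holds, and the
cost bounds follow from Lemma \ref{lm:cheap} and
$(1+\eta)(1+2\eta)\le1+4\eta$.

From now on, we cut walks into legs at all nodes of $P'$. Parts (a) and (b)
of Theorem \ref{th:split} remain true. A leg in $H_1$ or $H_2$ between two
portals $p$ and $q$ has length at least $b'(p,q)\ge a'(p,q)$. Applying the
theorem to every two nodes of $P$ therefore proves \eqref{eq:oblig}, and we
have a guess.

For a request $r$, take a shortest path in $H+a$ that realizes $L_r$. For a
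half, this path ends at the best portal. It consists of links and maximal
paths in $H$, and we replace each of the latter by the walk of Theorem
\ref{th:split}. Call the result the \emph{route} of $r$. The part of the
route between any two portals can be replaced by a link of $a'$ without
increasing its length. Thus only its first and last legs need edges of $G$,
and (i) follows from part (a).

For a short pair, part (b) shows that the first and last legs lie in $H_0$.
When $\ind(r)=h+1$, we use here that $2\lambda\le2^h$ for every finite
distance $\lambda$ in $H$. Since $L_r\ge1$, both terminals of a short pair
have positive index. Lemma \ref{lm:cheap} now completes the proof of (ii).

To prove (iii), suppose first that the route of $r=(s,t)$ visits no portal.
Then it is a single walk from Theorem \ref{th:split}, and by (a) it lies in
both $H_1$ and $H_2$. It meets $S$, since $s$ and $t$ are on different
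sides. We add to it a round trip to a portal, as provided by (c). Thus, in
all cases, we have a route of length at most $L'_r$ that passes through a
portal $p$, with its first leg in $H_1$ and its last leg in $H_2$.

Let $x$ and $y$ be the lengths of this route before and after $p$, and let
$q$ be its first portal. Then $\dist_{H_1}(s,q)+a'(q,p)\le x$. Hence both
$\dist_{H_1^++a'}(s,p)$ and $f_1(s,p)$ are at most $x$. Similarly,
$\dist_{H_2^++a'}(t,p)$ and $f_2(t,p)$ are at most $y$. By \eqref{eq:pi},
the halves have lengths at most $x+\frac{x+y}2$ and $y+\frac{x+y}2$.
\end{proof}

It remains to decide which pairs to keep. We would like to keep the short
pairs, but we do not know the lengths $L_r$. Fortunately, the costs at stake
are so small that a crude algorithm can make this decision. On arbitrary
networks with nonnegative costs and lengths, problem \eqref{mp:fix} has a
deterministic polynomial-time algorithm with ratio $O(\log^2(2K))$
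\cite{GH26}. Let $\beta=O(h^2)$ bound this ratio. Any polylogarithmic ratio,
such as that of \cite{CHKS10}, would serve equally well.

For each $i\in\{0,\dots,h+1\}$, we form an auxiliary instance of
\eqref{mp:fix}. Its commodities are the separated pairs of index $i$. Its
network consists of $G$ and the links of $a'$, which have zero cost. If
$i\le h$, it also has a \emph{bypass} edge of zero cost and length
$\eta2^i$ between the terminals of each of its commodities. We run the
$\beta$-approximation algorithm, and send each commodity along a shortest
path in the output. We halve a pair if its path uses any bypass edge, and
keep it otherwise. Each guess now determines the children $I_1$ and $I_2$.

Let $\delta=13\eta+8\beta(h+4)\eta$.

\begin{lemma}
\label{lm:step}
If $Z^*(I)<\infty$, then $Z^*(I_1)+Z^*(I_2)\le(1+\delta)Z^*(I)$ for some
guess.
\end{lemma}
\begin{proof}
Let $H$ attain $Z=Z^*(I)$, and take the guess of Lemma \ref{lm:guess}. Note
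that $\sum_{\mathrm{pairs}}d_rL_r\le Z/2$. In each auxiliary instance,
consider the solution consisting of $H_0$ and all edges of zero cost. By
(ii), the short pairs contribute at most $\eta Z$ over all instances. Any
other separated pair has a bypass of length
$\eta2^{\ind(r)}\le2\eta L_r$, so these pairs also contribute at most
$\eta Z$. The optimal values of the $h+2$ instances thus add up to at most
$(h+4)\eta Z$, and the computed solutions have total value at most
$\Delta=\beta(h+4)\eta Z$.

Let $Y$ be the set of edges of $G$ in these solutions. Then $c(Y)\le\Delta$,
the kept pairs have total demand-weighted length at most $\Delta$ in $Y+a'$,
and
\[
\sum_{\text{halved }r}d_r\,\eta2^{\ind(r)}\le\Delta.
\]
We use $H_j^+\cup Y$ in \eqref{mp:sub} for the child $I_j$. The edges cost
at most $(1+4\eta)c(H)+2\Delta$ in total. The kept pairs contribute at most
$2\Delta$. By (iii), the halved pairs contribute at most $1+13\eta$ times
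their contribution to $Z$, plus $4\Delta$. By (i), the contribution of every
other request grows by a factor of at most $1+9\eta$. The sum is at most
$(1+13\eta)Z+8\Delta$.
\end{proof}

When $\tau\le6$, we solve the subproblem by guessing where paths branch, as
in \cite{FR06,BDZ18}. Call the portals and terminals \emph{special} nodes.

\begin{lemma}
\label{lm:base}
If there are at most $q$ special nodes, $q\ge1$, we can list subsets of $E$
in time $\Lambda^{O(q^6)}$ so that for every $H\subseteq E$, some listed set
$H'$ has $c(H')\le c(H)$ and $\dist_{H'}\le\dist_H$ on the special nodes.
\end{lemma}
\begin{proof}
Take the canonical shortest path in $H$ between every two connected special
nodes. Any two of these paths are disjoint or intersect in one subpath. Mark
the special nodes and the ends of these intersections, and divide each path
at the marked nodes. We obtain $O(q^6)$ subpaths, any two of which are equal
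or edge-disjoint. Replace each distinct subpath by a cheapest path in $G$
with the same ends and no greater length, and let $H'$ be the union. Each
replacement is determined by two nodes and a length in $[\Lambda]$, and can
be computed by dynamic programming.
\end{proof}

The complete algorithm is as follows. If $\tau\le6$, it returns a 1-feasible
set of least value from the list of Lemma \ref{lm:base}. Otherwise, for each
guess, it solves both children recursively and forms the union of their
solutions. It returns a union of least value. A call with no candidates
fails, and a guess is discarded if either child fails.

\begin{theorem}
\label{th:main}
On networks that exclude a fixed minor, for any $\epsilon\in(0,1)$, we can
deterministically compute a solution to problem \eqref{mp:fix} of value at
most $(1+\epsilon)Z^*_{\ref{mp:two}}$, and a solution to the concave cost
multicommodity flow problem of value at most
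$(2+\epsilon)Z^*_{\ref{mp:conc}}$. The running time is
$2^{(\log(nD)/\epsilon)^{O(1)}}$ times a polynomial in the input size.
\end{theorem}
\begin{proof}
Let $\bar m=\lceil\log_{6/5}(2K)\rceil=O(h)$ and $\alpha=1+9\eta$. We prove
the following by induction on $m\le\bar m$. If $I$ has at most $6(6/5)^m$
terminals, then any returned set is $\alpha^m$-feasible. If also
$Z^*(I)<\infty$, then a set is returned, and its value is at most
$\bigl(\alpha^{\bar m}(1+\delta)\bigr)^mZ^*(I)$.

For $\tau\le6$, this follows from Lemma \ref{lm:base}, since feasibility and
the lengths of requests depend monotonically on the distances between
special nodes. For $\tau>6$, the hypothesis for $m-1$ applies to all
children. By Lemma \ref{lm:merge}, each union is $\alpha^m$-feasible, and
its value is at most $\alpha^{\bar m}$ times the sum of the two values.
Lemma \ref{lm:step} completes the induction.

For the initial subproblem, we lose a factor of at most
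$\exp(9\eta\bar m^2+\delta\bar m)=\exp(O(h^4\eta))$. This is at most
$1+\epsilon$ when $\eta$ is a sufficiently small constant times
$\epsilon/h^4$. Both guarantees now follow from Section \ref{sect:fixed},
after dividing $\epsilon$ by a constant.

The bound on $|P_0|$ does not depend on $P$, and the recursion has depth at
most $\bar m$. Hence every subproblem has polylogarithmically many portals.
The number of guesses in a call and the size of the list in Lemma
\ref{lm:base} are then $2^{(h/\eta)^{O(1)}}$, and so is the total number of
calls. Since $h=O(\log(nD/\epsilon))$, the running time is as claimed.
\end{proof}

\subsection{Extension to Length Constraints}
\label{sect:ext}

In the length-constrained Steiner forest problem, the edges have nonnegative
costs and lengths, and each pair has a \emph{budget} $u_k\in[1,u_{\max}]$:
\begin{equation}
\label{mp:lc}
Z^*_{\ref{mp:lc}}=\min\{c(H):H\subseteq E,\ \dist_H(s_k,t_k)\le u_k
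\text{ for }k\in[K]\}.
\end{equation}
We assume that the problem is feasible and that no pair is repeated.

\begin{theorem}
\label{th:lc}
On networks that exclude a fixed minor, for any $\epsilon\in(0,1)$, we can
deterministically compute $H\subseteq E$ with
$c(H)\le(1+\epsilon)Z^*_{\ref{mp:lc}}$ and
$\dist_H(s_k,t_k)\le(3+\epsilon)u_k$ for $k\in[K]$. The running time is
$2^{(\log(nu_{\max})/\epsilon)^{O(1)}}$ times a polynomial in the input
size.
\end{theorem}
\begin{proof}
Guess the largest edge cost $c^*$ in an optimal solution; the case $c^*=0$
is trivial. Delete the edges that cost more than $c^*$ or are longer than
$u_{\max}$. Round costs and lengths up to positive multiples of
$\epsilon c^*/n$ and $\epsilon/n$, respectively, and multiply the budgets by
$1+\epsilon$. The optimal solution stays feasible, and its cost grows by a
factor of at most $1+\epsilon$. After scaling, we have integer data with
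$\Lambda=(nu_{\max}/\epsilon)^{O(1)}$.

We run the same recursion with unit demands, letting each request carry a
budget $u_r$. We keep a separated pair if $\ind(r)=h+1$ or
$2u_r<2^{\ind(r)}$, and halve it otherwise. A request passed to a child gets
the budget $(1+17\eta)u_r$, and each new half gets
$\frac32(1+17\eta)u_r$. The base case returns a cheapest listed set that is
1-feasible and meets all budgets. Every other call returns a cheapest union.

Suppose that $H$ is 1-feasible and meets the budgets, and take the guess of
Lemma \ref{lm:guess}. Every kept pair is short, and every halved pair has
$L'_r\le(1+17\eta)u_r$. By (i)--(iii), the sets $H_1^+$ and $H_2^+$ meet the
budgets of the children. By induction, the algorithm returns a set of cost
at most $(1+4\eta)^{\bar m}$ times the optimum.

Let $\gamma=\alpha^{\bar m}(1+17\eta)$. By Lemma \ref{lm:merge} and
induction on $m$, a set returned for a subproblem with at most $6(6/5)^m$
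terminals is $\alpha^m$-feasible, gives each half a length of at most
$\gamma^mu_r$, and gives each pair a length of at most $3\gamma^mu_r$. We
choose $\eta$ as before and divide $\epsilon$ by a constant.
\end{proof}

\section{Lower Bounds for Planar Networks}
\label{sect:lower}

Problem \eqref{mp:fix} is the special case of problem \eqref{mp:conc} with
$\phi_e(x)=c_e+\ell_ex$ for $x>0$. We show that it is hard to approximate by
a reduction from vertex cover in cubic graphs, which is NP-hard to
approximate within some constant greater than 1 \cite{AK00}. The placement
of gadgets between two common nodes follows the NP-hardness proofs for
Steiner forest in \cite{Gas10,BHM11}.

Let $\Gamma$ be a cubic graph with $m$ edges and minimum vertex cover size
$\xi\ge m/3$. Our network has \emph{free} edges, of cost 0 and length 1, and
\emph{paid} edges, of cost 1 and length 0. Start with nodes $p,q,z$ and a
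free edge $qz$. For each vertex $x$ of $\Gamma$, add a node $s_x$, a free
edge $s_xp$, and a paid edge $s_xq$. For each edge $e$ of $\Gamma$, add a
\emph{gadget} with a node $v_e$ and, for each end $x$ of $e$, nodes $v_{ex}$
and $t_{ex}$, a free edge $v_{ex}t_{ex}$, and paid edges $v_ev_{ex}$,
$qv_{ex}$, and $pt_{ex}$. The commodities are the $3m$ pairs $(v_e,z)$ and
$(s_x,t_{ex})$, with unit demands and unit budgets.

Each gadget can be drawn as a hexagon through $p$ and $q$ with $v_e$ inside,
so the network is planar. The free edges are exactly the edges that leave
the set consisting of $p$, $z$, and the nodes $t_{ex}$. Hence every path of
a commodity has odd length.

\begin{theorem}
\label{th:hard}
There is an $\epsilon_0>0$ for which the following tasks are NP-hard on
planar networks: approximating problem \eqref{mp:fix} with unit demands to
within $1+\epsilon_0$; and finding, for problem \eqref{mp:lc} with unit
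budgets, a set of cost at most $(1+\epsilon_0)Z^*_{\ref{mp:lc}}$ in which
every pair has distance less than 3.
\end{theorem}
\begin{proof}
Given a vertex cover, take all free edges and the edges $s_xq$ for $x$ in
the cover. For each edge $e=xy$ of $\Gamma$, choose an end $x$ in the cover,
and take $v_ev_{ex}$, $qv_{ex}$, and $pt_{ey}$. Every commodity then has
distance 1. For a minimum cover, the cost is $3m+\xi$.

Conversely, suppose that every commodity has distance less than 3 in $H$,
and therefore distance 1. In the gadget of $e=xy$, each of the sets
$\{v_e\}$, $\{v_{ex},t_{ex}\}$, and $\{v_{ey},t_{ey}\}$ must be connected to
$\{p,q\}$, so $H$ has at least three paid edges there. Suppose that $H$
contains neither $s_xq$ nor $s_yq$. The paths from $s_x$, $s_y$, and $z$
then begin with a free edge, and must continue along paid edges. This forces
$pt_{ex}$, $pt_{ey}$, and two edges between $q$ and $v_e$, so the gadget has
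at least four paid edges in $H$. Thus the vertices $x$ with $s_xq\in H$,
together with one end of each edge that they do not cover, form a vertex
cover of size at most $c(H)-3m$. In particular, $Z^*_{\ref{mp:lc}}=3m+\xi$.

In problem \eqref{mp:fix}, we can assume that $H$ contains all free edges. A
distance of at least 3 can then be lowered to 1 by adding at most two paid
edges, which does not increase the objective. Hence
$Z^*_{\ref{mp:fix}}=6m+\xi\le19\xi$. Solving either task yields a vertex
cover of size at most $(1+19\epsilon_0)\xi$.
\end{proof}

The reduction runs in polynomial time. Therefore neither task has a
quasi-polynomial algorithm, unless all of NP does.

\subsection{A Lower Bound on the Integrality Gap}

The dual ascent method of \cite{BMW89,MS12} and the rounding algorithm of
\cite{GH26} are based on the disaggregated relaxation of problem
\eqref{mp:fix}, which we write as
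\begin{equation}
\label{mp:lp}
Z^*_{\ref{mp:lp}}=\min\Bigl\{\sum_e c_ey_e+\sum_k d_k\sum_e\ell_ex^k_e:
x^k\text{ is a unit $s_k$--$t_k$ flow},\ x^k_e\le y_e\Bigr\}.
\end{equation}
Fix an integer $q\ge4$. Let $G_0$ be a single edge of cost 1 and length 0,
whose ends are its \emph{poles}. To form $G_i$, join $q$ copies of $G_{i-1}$
in series, with poles $v_0,\dots,v_q$, and take $v_0$ and $v_q$ as the new
poles. Add nodes $s$ and $t$, and a commodity $(s,t)$ of demand $q^{2i-2}$.
For $1\le j\le q-1$, join $v_j$ to $s$ if $j$ is odd, and to $t$ if $j$ is
even, by an edge of cost 0 and length $q^{-i}$. Drawing $s$ above the series
and $t$ below it shows that $G_i$ is planar, with both poles on the outer
face. The network $G_q$ has size $n=\Theta(q^q)$ and total demand at most
$n^2$.

\begin{theorem}
\label{th:gap}
On the planar network $G_q$, we have
$Z^*_{\ref{mp:fix}}/Z^*_{\ref{mp:lp}}\ge q/7=\Omega(\log n/\log\log n)$.
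\end{theorem}
\begin{proof}
The $q^i$ edges of cost 1 in $G_i$ form a path between its poles, which we
call its \emph{spine}. In the relaxation, split the commodity of each copy
of $G_i$ equally among the spines of its $q-2$ inner copies of $G_{i-1}$.
Then we can take $y_e=1/(q-2)$ on all spine edges. There are $q^{q-i}$
copies of $G_i$, and the commodity of each pays $2q^{i-2}$. Hence
$Z^*_{\ref{mp:lp}}\le q^q/(q-2)+2q^{q-1}\le4q^{q-1}$.

Given a solution to \eqref{mp:fix}, charge each copy of $G_i$ for the chosen
edges in it and for the routing of all commodities created within it. We
claim that the charge is at least $q^i-(q-1)^i$, which is trivial for $i=0$.
For $i\ge1$, the path from $s$ to $t$ must cross one of the $q$ copies of
$G_{i-1}$ from pole to pole. If it follows the spine, that copy is charged
at least $q^{i-1}$. Otherwise it uses an edge of length at least
$q^{-(i-1)}$, and the commodity itself pays at least $q^{i-1}$. Applying the
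claim to the other $q-1$ copies gives a charge of at least
\[
q^{i-1}+(q-1)\bigl(q^{i-1}-(q-1)^{i-1}\bigr)=q^i-(q-1)^i.
\]
Therefore $Z^*_{\ref{mp:fix}}\ge q^q-(q-1)^q\ge\frac47q^q$.
\end{proof}

\end{document}
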